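\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\e{{\mathrm e}}
\def\d{{\mathrm d}}
\def\I{{\mathrm i}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\H{{\mathcal H}}
\def\A{{\mathcal A}}
\def\V{{\mathcal V}}
\def\D{{\mathcal D}}
\def\Ar{{\mathcal A}_{\mathrm R}}
\def\Al{{\mathcal A}_{\mathrm L}}
\def\Lf{L_{\mathrm F}}
\def\Pf{P_{\mathrm F}}
\def\Jf{J_{\mathrm F}}
\def\ep{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\dom}{{\rm Dom}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Brownian motion from the Unruh effect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum particle slides freely along a plane of constant proper acceleration $a$, and is coupled to a massive scalar field in the Minkowski vacuum. We prove that, for every nonzero coupling and every particle mass, its motion converges under diffusive rescaling to a Brownian motion. The diffusion constant is finite and strictly positive, a weak force produces a drift, and the ratio of diffusion constant to mobility is exactly $a/2\pi$. The result extends to all normal initial states and to a class of thermal Bose reservoirs. It thus derives diffusion and the Einstein relation for a quantum particle in the continuum from a Hamiltonian with no small parameter. The main step is a rigidity theorem for states that emit almost no radiation.
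\end{abstract}

\section{Introduction}

According to Unruh \cite{u}, an observer with constant proper acceleration $a$ should find the vacuum of a quantum field to be a heat bath at temperature $T=\frac{\hbar a}{2\pi ck_{\mathrm B}}$. De Bi\`evre and Merkli \cite{dbm} made a theorem of this. They showed that a weakly coupled two-level detector tends to its Gibbs state at temperature $T$, up to an error of second order in the coupling. Their detector follows a prescribed worldline.

A heat bath should do more than populate energy levels. Suppose you put a grain of dust on the frictionless floor of an accelerating elevator, with only the vacuum around it. If the vacuum is really warm, the grain should be slowed down and kicked about, and end up in Brownian motion. If you push it gently, it should drift. Einstein's relation between its diffusion constant $D$ and its mobility $\mu$ should then give back the temperature. In units where $\hbar=c=k_{\mathrm B}=1$,
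\begin{equation}\label{einstein}
\frac D\mu=\frac1\beta=\frac a{2\pi}.
\end{equation}
Such a Brownian motion has been discussed in the physics literature by means of Langevin equations \cite{iyz,kp}. It is far from clear that it follows from the Schr\"odinger equation. The grain has continuous spectrum and unbounded velocity. The faster it goes, the less it is scattered, so no spectral gap is to be expected. At strong coupling it might be trapped by its own field.

We prove here that the picture is correct at every nonzero coupling. Let $x(t)$ be the Heisenberg position of the particle on the floor, in the presence of a force $\ep F$. We show that there is a constant $0<D<\infty$ such that, for every initial density matrix $\varrho$ of particle and field,
\begin{equation}\label{intro}
\lim_{\ep\to0}{\rm Tr}\,\varrho\ \e^{\I\ep\,\xi\cdot x(\tau/\ep^2)}=\e^{\tau(\I\beta D\,\xi\cdot F-D\xi^2)}.
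\end{equation}
The coupling and the mass are held fixed in this limit. More generally, the outcomes of successive position measurements have in the limit the joint law of a Brownian motion. Although $D$ and $\mu$ depend on all the details of the model, (\ref{einstein}) holds with no error term.

The theorem also applies to ordinary heat baths with short memory, and so bears on the problem of deriving diffusion from quantum mechanics. Apart from solvable models with linear equations of motion \cite{fkm,cl}, the rigorous results known to us need a small coupling. In \cite{er,esy} the coupling tends to zero as the time grows. The closest results are those of De Roeck, Fr\"ohlich and Pizzo \cite{dfp} on diffusion, and of De Roeck, Fr\"ohlich and Schnelli \cite{dfs} on the Einstein relation. They concern a particle on a lattice, with a small fixed coupling to an independent reservoir at each site. De Roeck and Fr\"ohlich \cite{df} and De Roeck and Kupiainen \cite{dk} treat reservoirs with slowly decaying correlations, which we do not cover, for a heavy, weakly coupled lattice particle with internal levels. These works expand around a Markovian approximation, and on a lattice the momentum space is compact. We have neither feature at our disposal.

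As in \cite{se,dbm}, we start from the Bisognano--Wichmann theorem \cite{biwi}, and we use the perturbation theory of KMS states \cite{djp}. We then argue in time rather than by spectral deformation. Quanta that have left the particle do not return, so a state either loses norm by radiation or almost stops radiating. We show that the second case only occurs near equilibrium. This way of reasoning comes from Lax--Phillips theory \cite{lp} and from work on confined classical particles \cite{jp,ksk}. We also borrow the pull-through compactness argument used for ground states \cite{ge}. The new point is that the absence of radiation at very long wavelengths, combined with the KMS condition, bounds the momentum of the particle. The passage from decay to (\ref{intro}) is in the spirit of Gordin's central limit theorem \cite{go}, and the scaling of the force is that of Lebowitz and Rost \cite{lr}.

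Section \ref{s:model} contains the model and the statement. Section \ref{s:proof} reduces the proof to a decay estimate for the Liouvillean. That estimate and the positivity of $D$ are proved in Section \ref{s:spec}. The construction of the dynamics and the elementary bounds are deferred to Section \ref{s:tech}.

\section{The model and the result}\label{s:model}

\subsection{The free field}

Consider the Klein--Gordon field of mass $m>0$ in $n+1$ space dimensions, $n\ge1$. Points of the right wedge are written $(u\sinh at,u\cosh at,x)$ with $u>0$, $t\in\R$, $x\in\R^n$. The floor is the surface $u=1/a$, and $t$ is its proper time. We parametrize the mass shell by $(\nu\cosh as,-\nu\sinh as,k)$, where $\nu=(m^2+k^2)^{1/2}$. The one-particle space is then
$$
\mathfrak h=L^2(\R\times\R^n,\d s\,\d k).
$$
Let $\mathcal F$ be the Fock space over $\mathfrak h$, with vacuum $|0\ra$ and annihilation operators $b(s,k)$, and set $\Phi(f)=b^*(f)+b(f)$. Up to a constant factor, the field at the point $(t,u,x)$ is
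\begin{equation}\label{field}
\Phi\big(\e^{\I\nu u\sinh a(s+t)-\I k\cdot x}\big).
\end{equation}
Boosts and translations along the floor are thus generated by
$$
\Lf=\d\Gamma(K),\quad K=-\I\partial_s,\qquad \Pf=\d\Gamma(k).
$$
Under $\e^{-\I t\Lf}$ every quantum moves to the right in the variable $s$, with unit speed.

Put $\beta=2\pi/a$, $(j_{\mathrm F}f)(s,k)=\overline{f(s,-k)}$ and $\Jf=\Gamma(j_{\mathrm F})$. For the free field, the Bisognano--Wichmann theorem \cite{biwi} reads as follows. The algebra of the right wedge is
$$
\Ar=\{\e^{\I\Phi(f)}\,|\,f\in\mathfrak h_{\mathrm R}\}'',\qquad \mathfrak h_{\mathrm R}=\{f\,|\,\e^{-\beta K/2}f=j_{\mathrm F}f\}.
$$
The vacuum is cyclic and separating for it, with modular operator $\e^{-\beta\Lf}$ and modular conjugation $\Jf$. The commutant is the algebra $\Al=\Jf\Ar\Jf$ of the left wedge.

\subsection{The particle and the observables}

The particle has position $x\in\R^n$, momentum $p=-\I\nabla_x$ and kinetic energy $p^2/2M$ in the frame of the floor. The Hilbert space is $\H=L^2(\R^n)\otimes\mathcal F$, and the total momentum is
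$$
q=p+\Pf.
$$
The position cannot have an equilibrium distribution. We therefore introduce the algebra of translation invariant observables
$$
\A=\{\e^{\I y\cdot p},\ A(x)\ |\ y\in\R^n,\ A\in\Ar\}'',\qquad A(x):=\e^{-\I x\cdot\Pf}A\,\e^{\I x\cdot\Pf}.
$$
It describes the momentum of the particle and the field as seen from the particle. It commutes with $\e^{\I y\cdot q}$ and with $\Al$. The uncoupled equilibrium state is represented by $\Omega_0=\gamma\otimes|0\ra$, where $\gamma$ is the normalized Gaussian whose Fourier transform is proportional to $\e^{-\beta p^2/4M}$.

\subsection{The coupled system}

As in \cite{dbm}, the particle couples to the field smeared around its position. The evolution in $t$ is generated by
\begin{equation}\label{ham}
H=\frac{p^2}{2M}+\Lf+\phi(x),\qquad \phi(x)=\Phi(\e^{-\I k\cdot x}g),
\end{equation}
where, by (\ref{field}),
\begin{equation}\label{gunruh}
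g(s,k)=\lambda\int\d u\,\d y\ \rho(u,y)\,\e^{\I\nu u\sinh as-\I k\cdot y}.
\end{equation}
Here $\lambda\in\R\setminus\{0\}$ is the coupling constant. The profile $\rho\in C_0^\infty((0,\infty)\times\R^n)$ is nonnegative, radial in $y$ and not identically zero. One should think of it as concentrated near $(1/a,0)$.

Write $\hat g(E,k)=\int\e^{-\I Es}g(s,k)\,\d s$. We will use only the following properties of $g$, which are verified in Section \ref{s:cond}.

\medskip
\noindent{\bf Condition (G).} {\it The function $g$ is a Schwartz function, radial in $k$, and
\begin{equation}\label{kms}
\overline{\hat g(-E,k)}=\e^{-\beta E/2}\hat g(E,k).
\end{equation}
Moreover $\hat g(0,0)\ne0$, and $\hat g(\cdot,0)$ has at most countably many real zeros.}
\medskip

Relation (\ref{kms}) says that $g\in\mathfrak h_{\mathrm R}$. Let $\D_0\subset\H$ be the space of vectors with finitely many quanta and Schwartz wave functions. We prove the next statement in Section \ref{s:tech}.

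\begin{proposition}\label{p:dyn}
The operators $H-F\cdot x$, $F\in\R^n$, and $H-q^2/2M$ are essentially self-adjoint on $\D_0$. The maps $\alpha_t(A)=\e^{\I tH}A\e^{-\I tH}$ are automorphisms of $\A$. The unit vector
$$
\Omega={\rm const}\cdot\e^{-\beta(H-q^2/2M)/2}\,\Omega_0
$$
is well defined, and $\omega=\la\Omega,\cdot\,\Omega\ra$ is a $(\beta,\alpha_t)$-KMS state on $\A$.
\end{proposition}

\subsection{The result}

Fix $F\in\R^n$. For $0<\ep\le1$ define the driven evolution and the rescaled position by
$$
\alpha_t^\ep(A)=\e^{\I t(H-\ep F\cdot x)}A\,\e^{-\I t(H-\ep F\cdot x)},\qquad X_\ep(\tau)=\ep\,\alpha^\ep_{\tau/\ep^2}(x).
$$
We write $O(t^{-\infty})$ for a quantity that is $O(t^{-l})$ for every $l$.

\begin{theorem}\label{t:main}
Let $n\ge1$ and $M>0$. Let $g$ be given by (\ref{gunruh}) and $\beta=2\pi/a$ or, more generally, let $\beta>0$ and $g$ satisfy Condition (G). Let $\varrho$ be any density matrix on $\H$.

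{\rm(i)} For all $A\in\A$, $\ \lim_{t\to\infty}{\rm Tr}\,\varrho\,\alpha_t(A)=\omega(A)$.

{\rm(ii)} The velocity autocorrelation $C(t)=M^{-2}\omega(p_1\alpha_t(p_1))$ is $O(|t|^{-\infty})$, and
$$
D:=\frac12\int_\R C(t)\,\d t>0.
$$
Furthermore $\la\Omega,\e^{\I tH}x^2\e^{-\I tH}\Omega\ra=2nDt+O(1)$ as $t\to\infty$.

{\rm(iii)} Let $B_\tau$ be the Brownian motion in $\R^n$ with $B_0=0$, mean $\beta DF\tau$ and covariance $2D\tau$. Let $0<\tau_1<\dots<\tau_r$, let $f_1,\dots,f_r$ be bounded Borel functions that are continuous almost everywhere, and set
$\Theta_\ep=f_r(X_\ep(\tau_r))\cdots f_1(X_\ep(\tau_1))$. Then
\begin{equation}\label{fdd}
\lim_{\ep\to0}{\rm Tr}\,\Theta_\ep\varrho\,\Theta_\ep^*={\mathbb E}\prod_{j=1}^r|f_j(B_{\tau_j})|^2.
\end{equation}
\end{theorem}

If the $f_j$ are indicator functions of boxes, the trace in (\ref{fdd}) is the probability that successive measurements find the rescaled position in these boxes. The disturbance caused by each measurement is included. The mean of $B_\tau$ identifies the mobility as $\mu=\beta D$, which is (\ref{einstein}).

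\medskip
{\it Remarks.} 1) One may start with the field in the Minkowski vacuum and the particle in an arbitrary state. No moment condition is imposed on $\varrho$.

2) For $\lambda=0$ the motion is ballistic. For $\lambda\neq0$ there are no exceptional values of the parameters.

3) We make no claim about a stationary drift under a fixed force. The massless Klein--Gordon field is not covered either, since (\ref{gunruh}) is not a Schwartz function when $m=0$.

\subsection{The condition on the form factor}\label{s:cond}

\begin{proposition}
The function (\ref{gunruh}) satisfies Condition (G) with $\beta=2\pi/a$.
\end{proposition}

{\it Proof.} It is a Schwartz function of the variables $(\nu\sinh as,k)$. So it decays, with all its derivatives in $(s,k)$, faster than any power of $\nu\cosh as$. As $\nu\ge m>0$, $g$ is a Schwartz function and $\hat g(\cdot,0)$ is entire. Since $u>0$ on the support of $\rho$, $g(\cdot,k)$ is analytic and bounded in the strip $0<{\rm Im}\,s<\pi/a$, and $g(s+\I\pi/a,k)=\overline{g(s,k)}$. This gives (\ref{kms}). Finally,
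$\hat g(0,0)=\frac{2\lambda}a\int\rho(u,y)K_0(mu)\,\d u\,\d y\ne0$,
because the Bessel function $K_0$ is positive. \qed

A second example is the quantum version, at any positive temperature, of the friction model of Bruneau and De Bi\`evre \cite{bdb}. There an independent three-dimensional wave field is attached to each point of $\R^n$. In the Araki--Woods representation, the modes that couple to the particle are described by (\ref{ham}) with
$$
\hat g(E,k)=\lambda\,\hat\sigma_1(k)\,\hat\sigma_2(|E|)\Big(\frac E{1-\e^{-\beta E}}\Big)^{1/2}.
$$
Condition (G) holds if the profiles $\sigma_1,\sigma_2$ are real, radial, smooth and compactly supported, with nonzero integrals.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Strategy}

Rescaling $x$ preserves Condition (G), so we set $M=1$ from now on. The proof has three steps.

(a) We implement the dynamics of $\A$ by a Liouvillean $L$ with $L\Omega=0$, and observe that quanta far out in the variable $s$ move almost freely (Section \ref{s:pert}).

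(b) We reduce the theorem to the statement that a vector orthogonal to $\Omega$ eventually emits at least one quantum (Sections \ref{s:red} and \ref{s:clt}).

(c) We prove this statement by classifying the vectors that do not radiate. The same analysis shows that $D\neq0$ (Section \ref{s:spec}).

\subsection{Perturbation theory and propagation estimates}\label{s:pert}

Define
$$
L_0=\tfrac12p^2-\tfrac12q^2+\Lf,\qquad L=L_0+\Phi(G),\qquad G=\e^{-\I k\cdot x}g-\bar g,
$$
and $U_t=\e^{-\I tL}$. For $\kappa\in\R^n$ let $L_\kappa=L+\kappa\cdot p+\kappa^2/2$. Throughout, $W$ denotes a real affine function of $x$, $p$ and $q$. The three lemmas of this subsection are proved in Section \ref{s:tech}.

\begin{lemma}\label{l:liou}
Each $L+W$ is essentially self-adjoint on $\D_0$. For $A\in\A$,
\begin{equation}\label{impl}
\e^{-\I\kappa\cdot x}\e^{\I t(H-F\cdot x)}\e^{\I\kappa\cdot x}A\,\e^{-\I t(H-F\cdot x)}
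=\e^{\I t(L_\kappa-F\cdot x)}A\,\e^{-\I t(L-F\cdot x)}\in\A.
\end{equation}
The vectors $\Omega_0$ and $\Omega$ are cyclic and separating for $\A$. The modular operator of $\Omega$ is $\e^{-\beta L}$, and its modular conjugation satisfies $JpJ=q$, $JxJ=-x$.
\end{lemma}

Let $\la k\ra=(1+k^2)^{1/2}$ and
$$
N=1+\d\Gamma(\la k\ra),\qquad N_\sigma=1+\d\Gamma(\la k\ra1_{s\le\sigma}),\qquad \Lambda=\la p\ra+N.
$$
The operators $p,q,N$ commute and $|p-q|\le N$. We also need the projections
$$
\Pi^+_\sigma=\Gamma(1_{s\le\sigma}),\qquad\Pi^-_\sigma=\Gamma(1_{s\ge\sigma}),\qquad\Pi_R=\Pi^+_R\Pi^-_{-R}.
$$
For large $R$, $\Pi_R^+$ excludes outgoing quanta and $\Pi^-_{-R}$ excludes incoming ones. All these projections commute with each other and with $x,p,q,N$.

\begin{lemma}\label{l:prop}
Let $V_t=\e^{-\I t(L+W)}$ and $2l\in{\mathbb N}$. The following bounds hold with constants independent of $W$.

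{\rm(a)} If $\pm\sigma>0$ and $\pm(\sigma+t)>0$, then
$$
\|\Pi^\pm_{\sigma+t}V_t-V_t\Pi^\pm_\sigma\|\le C_l\min(|\sigma|,|\sigma+t|)^{-l}.
$$

{\rm(b)} $\|N_{\sigma+t}^lV_tN_\sigma^{-l}\|\le C_l\la t\ra^{2l}$, also for $N_\infty=N$. In particular,
\begin{equation}\label{fresh}
\|1_{N>R^3}\,\Pi^+_RV_{2R}\Pi^-_{-R}\|=O(R^{-\infty}).
\end{equation}

{\rm(c)} If $W$ does not contain $x$, then $\|[p,V_t]\psi\|+\|[q,V_t]\psi\|\le C|t|\la t\ra\|N^{1/2}\psi\|$.

\noindent For fixed $W$ one has in addition:

{\rm(d)} $\|\Lambda^lV_t\Lambda^{-l}\|$ is polynomially bounded in $t$. The common domain $\D$ of all polynomials $Z$ in $x,p,q,N$ is invariant under $V_t$ and $\e^{-\I tH}$, and $\|ZV_t\psi\|$ is polynomially bounded for $\psi\in\D$.
\end{lemma}

\begin{lemma}\label{l:omega}
Every eigenvector $\psi$ of $L+W$ lies in $\dom(N^l)$ for all $l$ and satisfies $\|(1-\Pi_R)\psi\|=O(R^{-\infty})$. Moreover $\Omega\in\D$, and for every $W$,
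\begin{equation}\label{loc}
\|(1-\Pi_R)W\Omega\|=O(R^{-\infty}).
\end{equation}
\end{lemma}

Both $L$ and $\Omega$ are invariant under the orthogonal group of $\R^n$. Hence $p\Omega$ and $x\Omega$ are orthogonal to $\Omega$, and their correlation matrices are multiples of the identity.

\subsection{Reduction to a decay estimate}\label{s:red}

The estimate on which everything rests is the following. It is proved in Section \ref{s:decay}.

\begin{theorem}\label{t:decay}
If $h\perp\Omega$, then $\|\Pi^+_{t/2}U_th\|\to0$ as $t\to+\infty$. If $h$ is a linear combination of the vectors $p_i\Omega$ and $x_i\Omega$, then $\|\Pi^+_{t/2}U_th\|=O(t^{-\infty})$.
\end{theorem}

{\it Proof of Theorem \ref{t:main}, (i) and (ii).} Since $\Pi^+_{t/2}\to1$ strongly, $U_t\to|\Omega\ra\la\Omega|$ weakly. We argue as in \cite{dbm}. For $A\in\A$ and $A'\in\A'$,
$$
\la h,\alpha_t(A)A'\Omega\ra=\la U_tA'^*h,A\Omega\ra\to\la h,A'\Omega\ra\,\omega(A).
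$$
As $\A'\Omega$ is dense, (i) follows. By Theorem \ref{t:decay} and (\ref{loc}), the functions
$$
C(t)=\la U_tp_1\Omega,p_1\Omega\ra\quad\mbox{and}\quad\la U_tx_1\Omega,p_1\Omega\ra
$$
are $O(|t|^{-\infty})$. Now $\e^{\I tH}x\e^{-\I tH}\Omega=x\Omega+\int_0^tU_{-t'}p\Omega\,\d t'$. The squared norm of this vector is
$$
n\int_{-t}^t(t-|t'|)C(t')\,\d t'+O(1)=2nDt+O(1).
$$
In particular $D\ge0$. Strict positivity is shown in Section \ref{s:pos}. \qed

The temperature enters the mobility through Kubo's identity.

\begin{lemma}\label{l:kubo}
The function $\chi(t)=2\,{\rm Im}\la U_tx_1\Omega,p_1\Omega\ra$ satisfies $\int_0^\infty\chi(t)\,\d t=\beta D$.
\end{lemma}

{\it Proof.} Put $v=p_1\Omega$ and $z=x_1\Omega$. By Lemma \ref{l:liou}, $Jz=-z$ and $q_1\Omega=Jv=\e^{-\beta L/2}v$. From $\I[L,x]=p-q$ we get $\I Lz=(1-\e^{-\beta L/2})v$. The spectral measure of $L$ in $v$ has a continuous density $S$, with $2\pi S(0)=2D$. Since $J$ commutes with $U_t$,
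$$
\chi(t)=-\I\la z,\e^{\I tL}(1+\e^{-\beta L/2})v\ra=\int\frac{1-\e^{-\beta E}}E\,\e^{\I tE}S(E)\,\d E.
$$
Being real and of positive type, $\chi$ is even. It is integrable, and Fourier inversion gives $\int_\R\chi=2\pi\beta S(0)=2\beta D$. \qed

\subsection{The diffusive limit}\label{s:clt}

Call a family of contractions $A^\ep\in\A$ a {\it future family} if $\|[\Pi^+_R,A^\ep]\|=O(R^{-\infty})$ uniformly in $\ep$. Such observables are insensitive to quanta emitted long ago.

\begin{proposition}\label{p:aver}
Let $A^\ep$ be a future family, $\xi\in\R^n$ and $\tau>0$. Then
$\widetilde A^\ep=\e^{-\I\ep\xi\cdot x}\alpha^\ep_{\tau/\ep^2}(\e^{\I\ep\xi\cdot x}A^\ep)$
is a future family, and as $\ep\to0$,
$$
\widetilde A^\ep-\e^{\tau(\I\beta D\,\xi\cdot F-D\xi^2)}\,\omega(A^\ep)\to0\quad\mbox{weakly.}
$$
\end{proposition}

{\it Proof.} Set $W_1=\xi\cdot p-F\cdot x$, $W_2=-F\cdot x$ and
$$
A_t=\e^{\I t(L+\ep W_1)}A^\ep\e^{-\I t(L+\ep W_2)},\qquad\varphi(t)=\omega(A_t).
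$$
By (\ref{impl}), $A_t\in\A$ and $\widetilde A^\ep=\e^{\I\tau\xi^2/2}A_{\tau/\ep^2}$. Moving $\Pi_R^+$ through the three factors of $A_t$ with Lemma \ref{l:prop}(a), we find
\begin{equation}\label{fut}
\|[\Pi^+_R,A_t]\|=O(R^{-\infty})\quad\mbox{uniformly in $\ep$ and $t\ge0$.}
\end{equation}
This proves the first assertion. In the rest of the proof, $o(1)$ denotes a bounded quantity that tends to zero when $\ep\to0$ and $t\to\infty$ in any manner.

We first show that, for fixed $h_1,h_2\in\H$,
\begin{equation}\label{forget}
\la h_1,A_th_2\ra=\la h_1,h_2\ra\varphi(t)+o(1).
\end{equation}
Since $\A'\Omega$ is dense, we may take $h_2=\Omega$, and then $h_1\perp\Omega$. For fixed $T$, $\e^{-\I T(L+\ep W_i)}\to U_T$ strongly. Hence $\la h_1,A_t\Omega\ra=\la U_Th_1,A_{t-T}\Omega\ra+o(1)$. The last scalar product is bounded by
$$
\|\Pi^+_{T/2}U_Th_1\|+\|h_1\|\,\|(1-\Pi^+_{T/2})A_{t-T}\Omega\|.
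$$
This is uniformly small for large $T$, by Theorem \ref{t:decay}, (\ref{loc}) and (\ref{fut}). So (\ref{forget}) holds.

Next we derive an equation for $\varphi$. As $L\Omega=0$,
\begin{equation}\label{phiprime}
\varphi'(t)=\I\ep\big(\la W_1\Omega,A_t\Omega\ra-\la\Omega,A_tW_2\Omega\ra\big).
\end{equation}
For $h=W_i\Omega$, Duhamel's formula gives
$$
\la h,A_t\Omega\ra=\la U_th,A^\ep\Omega\ra+\I\ep\int_0^t\big[\la W_1U_{t'}h,A_{t-t'}\Omega\ra-\la U_{t'}h,A_{t-t'}W_2\Omega\ra\big]\d t'.
$$
The integrand is $O(t'^{-\infty})$, uniformly in $t$ and $\ep$. To see this, insert $1=\Pi^+_{t'/2}+(1-\Pi^+_{t'/2})$. The first projection is controlled by Theorem \ref{t:decay} and the inequality
$$
\|\Pi^+_{t'/2}W_1U_{t'}h\|^2\le\|\Pi^+_{t'/2}U_{t'}h\|\,\|W_1^2U_{t'}h\|.
$$
The second is controlled by (\ref{loc}) and (\ref{fut}). The remaining factors grow polynomially, by Lemma \ref{l:prop}(d). In the same way $\la U_th,A^\ep\Omega\ra=O(t^{-\infty})$.

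For fixed $t'$ we apply (\ref{forget}), and use $\varphi(t-t')=\varphi(t)+O(\ep t')$ and $W_1-W_2=\xi\cdot p$. Dominated convergence yields
$$
\la h,A_t\Omega\ra=\I\ep\Big(\varphi(t)\int_0^\infty\la U_{t'}h,\xi\cdot p\,\Omega\ra\,\d t'+o(1)\Big)+O(\la t\ra^{-2}).
$$
The same argument applies to $A_t^*$, with $W_1$ and $W_2$ exchanged. It shows that $\la\Omega,A_th\ra$ is given by the same expression with the integral replaced by its complex conjugate. Thus (\ref{phiprime}) becomes
$$
\varphi'=-\ep^2\big(\vartheta\varphi+o(1)\big)+O(\ep\la t\ra^{-2}),\qquad
\vartheta=\xi^2\int_0^\infty C-\I\,\xi\cdot F\int_0^\infty\chi.
$$
Integration gives $\varphi(\tau/\ep^2)-\e^{-\vartheta\tau}\varphi(0)\to0$.

By (\ref{forget}) and Lemma \ref{l:kubo}, this is the assertion, except that $D\xi^2$ is replaced by $D'\xi^2$, with $D'=\int_0^\infty C-\I/2$. Clearly ${\rm Re}\,D'=D$. Taking $A^\ep=1$ and $F=0$, we see that $\e^{\I\xi\cdot X_\ep(\tau)}\to\e^{-\tau D'\xi^2}$ weakly. Replacing $\xi$ by $-\xi$ takes the adjoint on the left and does not change the right. So $D'$ is real. \qed

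{\it Proof of Theorem \ref{t:main}, (iii).} Write $X_j=X_\ep(\tau_j)$ and consider
$$
Z_\ep=\e^{-\I\eta_1\cdot X_1}\cdots\e^{-\I\eta_r\cdot X_r}\,\e^{\I\xi_r\cdot X_r}\cdots\e^{\I\xi_1\cdot X_1}.
$$
Put $\zeta_j=\sum_{i\ge j}(\xi_i-\eta_i)$, $\tau_0=0$, $A^\ep_{r+1}=1$, and define downwards
$$
A^\ep_j=\e^{-\I\ep\zeta_j\cdot x}\,\alpha^\ep_{(\tau_j-\tau_{j-1})/\ep^2}\big(\e^{\I\ep\zeta_j\cdot x}\,\e^{-\I\ep\xi_j\cdot x}A^\ep_{j+1}\e^{\I\ep\xi_j\cdot x}\big).
$$
Then $Z_\ep=\e^{\I\ep\zeta_1\cdot x}A_1^\ep$. Conjugation by $\e^{\I\ep\xi_j\cdot x}$ preserves future families, and this unitary tends strongly to $1$. Applying Proposition \ref{p:aver} $r$ times, we find that $Z_\ep$ converges weakly to
$$
\prod_j\e^{(\tau_j-\tau_{j-1})(\I\beta D\,\zeta_j\cdot F-D\zeta_j^2)}={\mathbb E}\prod_j\e^{\I(\xi_j-\eta_j)\cdot B_{\tau_j}}.
$$
This proves (\ref{fdd}) for trigonometric polynomials.

For general $f_j$, it suffices to treat a pure state $\psi$. We replace $f_1,f_2,\dots$ in this order by trigonometric polynomials $\tilde f_1,\tilde f_2,\dots$. The $j$-th replacement changes $\Theta_\ep\psi$ by at most $\prod_{i>j}\|f_i\|_\infty$ times
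$$
\|(f_j-\tilde f_j)(X_j)\,\tilde f_{j-1}(X_{j-1})\cdots\tilde f_1(X_1)\psi\|.
$$
Apply L\'evy's continuity theorem to the spectral measure of $X_j$. It shows that the square of this norm tends to ${\mathbb E}\,|(f_j-\tilde f_j)(B_{\tau_j})|^2\prod_{i<j}|\tilde f_i(B_{\tau_i})|^2$. The choice of $\tilde f_j$ makes this as small as we wish. \qed

\section{Analysis of $L$}\label{s:spec}

\subsection{The pull-through formula}

Let $L^k=L-k\cdot q-k^2/2=\e^{-\I k\cdot x}L_{-k}\e^{\I k\cdot x}$. The commutation relations give $b(s,k)L=(L^k-\I\partial_s)b(s,k)+G(s,k)$. For $\psi\in\dom(N^{1/2})$ we therefore have, in $L^2(\R^{1+n};\H)$,
\begin{equation}\label{pull}
\e^{\I tL^k}b(s+t,k)U_t\psi=b(s,k)\psi-\I\int_0^t\e^{\I t'L^k}G(s+t',k)U_{t'}\psi\,\d t'.
\end{equation}
Define the bounded operators
$$
T^\pm(s,k)=\I\int_0^{\pm\infty}\e^{\I tL^k}G(s+t,k)U_t\,\d t,\qquad\Xi=-\I(T^+-T^-).
$$
On the half-space $\pm s\ge0$, $\|T^\pm(s,k)\|$ decays faster than any power of $|s|+|k|$.

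We say that $\psi$ {\it does not radiate} if it lies in $\dom(p)\cap\dom(q)\cap\dom(N^{1/2})$ and
$$
b(s,k)\psi=T^+(s,k)\psi=T^-(s,k)\psi\quad\mbox{for almost all }(s,k).
$$
Let $\V$ be the space of such vectors. By (\ref{pull}) and Lemma \ref{l:prop}, it is invariant under $U_t$.

The relation $\Xi(s,k)\psi=0$ will be used at small $k$. Put $Y_t(k)=\e^{\I tL_{-k}}U_t$ and $Y'_t(k)=\e^{\I tL^k}U_t$. By (\ref{kms}), $\hat g(0,k)$ is real, so
\begin{eqnarray}
\Xi(s,k)&=&\hat g(0,k)(\e^{-\I k\cdot x}-1)+\e^{-\I k\cdot x}\int g(s+t,k)(Y_t(k)-1)\,\d t\nonumber\\
&&-\int\bar g(s+t,k)(Y'_t(k)-1)\,\d t.\label{xi}
\end{eqnarray}
With $p(t)=U_{-t}pU_t$ and $q(t)=U_{-t}qU_t$,
\begin{equation}\label{cocycle}
\begin{split}
Y_t(k)-1&=-\I\int_0^tY_{t'}(k)\big(k\cdot p(t')-k^2/2\big)\d t',\\
Y'_t(k)-1&=-\I\int_0^tY'_{t'}(k)\big(k\cdot q(t')+k^2/2\big)\d t'.
\end{split}
\end{equation}
Lemma \ref{l:prop}(c) gives
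\begin{equation}\label{free}
\Big\|\int_0^t(p(t')-p)\psi\,\d t'\Big\|+\Big\|\int_0^t(q(t')-q)\psi\,\d t'\Big\|\le C\la t\ra^3\|N^{1/2}\psi\|.
\end{equation}
Finally let $g_0=\hat g(0,0)\neq0$ and $g_1=\int t\,g(t,0)\,\d t$, so that $\int t\,g(s+t,0)\,\d t=g_1-sg_0$. Differentiating (\ref{kms}) at $E=0$ gives
\begin{equation}\label{g1}
g_1-\bar g_1=\I\beta g_0/2.
\end{equation}
It is this nonzero number that will bound the momentum.

\begin{lemma}\label{l:compact}
Suppose that $\|p\psi_j\|+\|q\psi_j\|+\|N^{1/2}\psi_j\|$ is bounded, and that $b\psi_j-T^\pm\psi_j\to0$ in $L^2(\{\pm s>-\sigma\};\H)$ for both signs and every $\sigma$. Then a subsequence of $\psi_j$ converges in norm to an element of $\V$.
\end{lemma}

{\it Proof.} By (\ref{xi}), (\ref{cocycle}) and Lemma \ref{l:prop}(c),
$$
\Xi(s,k)\psi_j=\hat g(0,k)(\e^{-\I k\cdot x}-1)\psi_j+O(|k|)
$$
for $|s|,|k|\le1$, uniformly in $j$. The left side tends to zero in $L^2$ of this region. For small $\delta$, the average of $\|(\e^{-\I k\cdot x}-1)\psi_j\|^2$ over $|k|\le\delta$ thus has upper limit at most $C\delta^2$. Hence
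\begin{equation}\label{tight}
\lim_{R\to\infty}\sup_j\|1_{|x|>R}\,\psi_j\|=0.
\end{equation}

We claim that the functions $(s,k)\mapsto T^\pm(s,k)\psi_j$ are equicontinuous. Duhamel's formula and Lemma \ref{l:prop}(c) show that, locally uniformly in $t,k,k'$,
$$
\|(\e^{\I tL^k}-\e^{\I tL^{k'}})\psi\|\le C|k-k'|\,(\|q\psi\|+\|N^{1/2}\psi\|).
$$
As $g$ is a Schwartz function, it remains to show that $\e^{-\I k\cdot x}U_t\psi_j\to U_t\psi_j$ as $k\to0$, uniformly in $j$. This follows from (\ref{tight}), (\ref{cocycle}) and the identity $\e^{-\I k\cdot x}U_t=\e^{-\I tL^k}\e^{-\I k\cdot x}Y_t(k)$.

The functions equal to $T^\pm\psi_j$ on $\pm s>0$ are therefore equicontinuous on each half-space, and they have a common square integrable bound. Let $\eta>0$. Averaging over finitely many small cubes defines a finite rank projection $\pi$ on $\mathfrak h$ that changes each of these functions by at most $\eta$ in $L^2$. Consequently
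$$
\|(1-\Gamma(\pi))\psi_j\|^2\le\la\psi_j,\d\Gamma(1-\pi)\psi_j\ra=\|(1-\pi)b\psi_j\|_{L^2}^2\le\eta^2+o(1).
$$
For large $R$ and $j$, $\psi_j$ is thus within $2\eta$ of its image under the compact operator $1_{|x|\le R}1_{|p|\le R}\otimes1_{\d\Gamma(1)\le R}\,\Gamma(\pi)$. So the sequence is precompact. The bounds and the relations defining $\V$ pass to the limit by weak convergence. \qed

\subsection{Vectors that do not radiate}

\begin{lemma}\label{l:finite}
The space $\V$ is finite dimensional. It is the span of those eigenvectors of $L$ that lie in $\dom(p)\cap\dom(q)$. Every $\psi\in\V$ satisfies
\begin{equation}\label{balance}
\int\big[g(t,0)p(t)-\bar g(t,0)q(t)\big]\psi\,\d t=0.
\end{equation}
\end{lemma}

{\it Proof.} Let $\psi\in\V$ be a unit vector. The decay of $T^\pm$ gives $\|N^{1/2}\psi\|\le C$, with $C$ independent of $\psi$. By continuity $\Xi(s,k)\psi=0$ for all $(s,k)$. Divide (\ref{xi}) by $|k|$ and let $k\to0$ along an axis, using (\ref{cocycle}) and dominated convergence. We obtain $\psi\in\dom(x)$ and
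\begin{equation}\label{linear}
g_0x\psi+\int\d t\int_0^t\d t'\,\big[g(s+t,0)p(t')-\bar g(s+t,0)q(t')\big]\psi=0.
\end{equation}
Differentiation at $s=0$ and an integration by parts give (\ref{balance}).

By (\ref{linear}) and (\ref{free}), for $s=0$ and $s=1$,
$$
\|g_0x\psi+(g_1-sg_0)p\psi-(\bar g_1-sg_0)q\psi\|\le C.
$$
Hence $\|(p-q)\psi\|\le C$, and then $\|(x+\I\beta p/2)\psi\|\le C$ by (\ref{g1}). The square of the last norm is $\|x\psi\|^2+\beta^2\|p\psi\|^2/4-n\beta/2$. So $p$ and $q$ are bounded on the unit ball of $\V$. By Lemma \ref{l:compact} this ball is compact.

Being finite dimensional and invariant, $\V$ is spanned by eigenvectors. Conversely, let $\psi$ be an eigenvector in $\dom(p)\cap\dom(q)$. It lies in $\dom(N^{1/2})$ by Lemma \ref{l:omega}. The left side of (\ref{pull}) has norm $\|b(s+t,k)\psi\|$, which tends to zero locally in $L^2$ as $t\to\pm\infty$. Thus $\psi\in\V$. \qed

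The operator $L_\kappa$ arises from $L$ on replacing $p$ by $p+\kappa$ and leaving $q$ unchanged. With this replacement, (\ref{pull}), (\ref{xi}) and (\ref{cocycle}) hold for $L_\kappa$. So does (\ref{balance}), by the same proof, for every eigenvector of $L_\kappa$ in $\dom(p)\cap\dom(q)$.

\begin{lemma}\label{l:inter}
Let $Q\in\A$ with $Q\Omega\in\dom(p)$.

{\rm(a)} If $\e^{\I tL_\kappa}Q\e^{-\I tL}=\e^{\I tE}Q$ for all $t$, then $(p_1+\kappa_1)Q\Omega-Qp_1\Omega$ lies in the closed span of the eigenvectors of $L_\kappa$.

{\rm(b)} If $p_1Q\Omega-Qp_1\Omega=\widetilde Q\Omega$ with $\widetilde Q\in\A$, then $(\Pf)_1Q\Omega_0=-\widetilde Q\Omega_0$.
\end{lemma}

{\it Proof.} (a) The vector $Q\Omega$ is an eigenvector of $L_\kappa$. It lies in $\dom(q)$, because $Q$ commutes with $q$. Write (\ref{balance}) for $L_\kappa$ and $Q\Omega$, and subtract $Q$ times (\ref{balance}) for $L$ and $\Omega$. The terms containing $q$ cancel, and what is left is
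$$
\hat g(E-L_\kappa,0)\big[(p_1+\kappa_1)Q\Omega-Qp_1\Omega\big]=0.
$$
By Condition (G), the spectral measure of the vector in brackets is carried by a countable set.

(b) We first show that $\A'\Omega$ is a core for $p_1$. For a normalized Gaussian $f$, the operator $A_f=\int f(t)\alpha_t(\e^{\I yp_1})\,\d t$ is entire analytic for the modular group, so $A_f\Omega\in\A'\Omega$. As $f$ concentrates at $0$, the vector $A_f\Omega=\int f(t)U_{-t}\e^{\I yp_1}\Omega\,\d t$ tends to $\e^{\I yp_1}\Omega$ in the graph norm of $p_1$, by Lemma \ref{l:prop}(c). The closure of $\A'\Omega$ in this norm therefore contains the span of the spaces $\A'\e^{\I yp_1}\Omega$, $y\in\R$. This span is dense in $\H$ and invariant under $\e^{\I yp_1}$, so it is a core.

The identity $p_1Q=Qp_1+\widetilde Q$ holds on $\A'\Omega$, and hence on $\dom(p_1)$. Apply it to $\Omega_0$, and use $\Pf=q-p$ and $\Pf\Omega_0=0$. \qed

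\begin{proposition}\label{p:unique}
$\V=\C\Omega$.
\end{proposition}

{\it Proof.} Call $Q\in\A$ an eigenoperator if $\alpha_t(Q)=\e^{\I tE}Q$ for some $E$. The span $\mathcal N$ of the eigenoperators has the property that $\mathcal N\Omega$ is dense in the pure point subspace of $L$. Indeed, for $A\in\A$, any weak limit point $Q$ of $T^{-1}\int_0^T\e^{-\I tE}\alpha_t(A)\,\d t$ is an eigenoperator with $Q\Omega=1_{\{E\}}(L)A\Omega$.

For an eigenoperator, $Q\Omega\in\dom(q)$, and $Q\Omega=\e^{\beta E/2}JQ^*\Omega\in J\,\dom(q)=\dom(p)$. By Lemma \ref{l:finite}, the pure point subspace is finite dimensional and equals $\V=\mathcal N\Omega$.

Lemma \ref{l:inter} with $\kappa=0$ now shows that the finite dimensional space $\mathcal N\Omega_0$ is invariant under $(\Pf)_1$. All eigenvectors of $(\Pf)_1$ lie in $L^2(\R^n)\otimes|0\ra$. So for each eigenoperator $Q$ there is a measurable $f$ with $Q\Omega_0=f(p)\Omega_0$. Multiplying by $1_{|f(p)|\le c}$ and using that $\Omega_0$ is separating, we get $Q=f(p)$.

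Thus $Q$ commutes with $H_0=p^2/2+\Lf$. Differentiate the relation
$$
\e^{-\I tH_0}\e^{\I tH}Q\,\e^{-\I tH}\e^{\I tH_0}=\e^{\I tE}Q
$$
at $t=0$, between vectors with zero and one quantum. This gives $(f(p-k)-f(p))\,g(s,k)=0$ almost everywhere. Since $g(\cdot,k)\ne0$ for all small $k$, $f$ is constant. \qed

\subsection{Rigidity}

We now allow a small amount of radiation, and momenta that are large on the scale of the observation time. Let $\chi_R$ be the spectral projection onto $|p|+|q|+N\le R^4$.

\begin{proposition}\label{p:rigid}
There are $l_0$ and $R_0$ such that, for $R\ge R_0$, every unit vector $\psi=\chi_R\psi$ satisfies
\begin{equation}\label{rigid}
\|(1-\Pi^+_R)U_{2R}\psi\|+\|(1-\Pi^-_{-R})U_{-2R}\psi\|+|\la\Omega,\psi\ra|\ge R^{-l_0}.
\end{equation}
\end{proposition}

{\it Proof.} Otherwise there are $R_j\to\infty$ and unit vectors $\psi_j=\chi_{R_j}\psi_j$ for which the left side is at most $R_j^{-j}$. We show that Lemma \ref{l:compact} applies. It then produces a unit vector in $\V$ orthogonal to $\Omega$, contrary to Proposition \ref{p:unique}. We omit the index $j$, and all estimates are uniform along the sequence.

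{\it Step 1: the field.} For $v=U_{2R}\psi$, Lemma \ref{l:prop}(b) gives $\|Nv\|\le CR^6$. Hence
$$
\int_{s>R}\la k\ra\|b(s,k)v\|^2=\la v,(N-N_R)v\ra\le\|(1-\Pi_R^+)v\|\,\|Nv\|=O(R^{-\infty}).
$$
The same holds for $U_{-2R}\psi$ on $s<-R$. Use (\ref{pull}) with $t=\pm2R$. For $\pm s>-R$, extending the integral to $\pm\infty$ only involves $g(s',k)$ with $|s'|>R$. We obtain
\begin{equation}\label{approx}
\int_{\pm s>-R}\la k\ra\|b(s,k)\psi-T^\pm(s,k)\psi\|^2=O(R^{-\infty}).
\end{equation}
It follows that $\|N^{1/2}\psi\|\le C$, and that $\Xi\psi=O(R^{-\infty})$ in $L^2(\{|s|<R\};\H)$. It remains to bound $p\psi$ and $q\psi$.

{\it Step 2: long wavelengths.} Iterate (\ref{cocycle}) once. Since $\|\Lambda^2\psi\|\le CR^8$, Lemma \ref{l:prop}(d) bounds the second order terms by $k^2R^8$ times a polynomial in $|t|$, for $|k|\le1$. In the first order terms we use (\ref{free}). For $|s|\le3$, (\ref{xi}) becomes
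\begin{eqnarray}
\Xi(s,k)\psi&=&\hat g(0,k)\,w-\I(g_1-sg_0)\,\e^{-\I k\cdot x}k\cdot p\,\psi\nonumber\\
&&+\,\I(\bar g_1-sg_0)\,k\cdot q\,\psi+O(|k|+k^2R^8),\label{expand}
\end{eqnarray}
where $w=(\e^{-\I k\cdot x}-1)\psi$.

Fix a unit vector $e\in\R^n$ and put $\delta=R^{-12}$. The ball $|k-\delta e|\le\delta^2$ has volume of order $R^{-24n}$. By Step 1 we can therefore choose $k$ in this ball, $s_1\in[0,1]$ and $s_2\in[2,3]$ such that $\Xi(s_i,k)\psi=O(R^{-\infty})$ for $i=1,2$.

From (\ref{expand}) we first get $\|w\|=O(\delta R^4)$. The momentum support of $w$ lies in $|p|\le R^4+1$, so $\|pw\|=O(\delta R^8)$. Consequently
$$
(\e^{-\I k\cdot x}-1)p\psi=pw+k\,\e^{-\I k\cdot x}\psi=O(\delta R^8).
$$
We may thus drop the factor $\e^{-\I k\cdot x}$ in the second term of (\ref{expand}). After division by $\delta$,
\begin{equation}\label{key}
g_0\,\frac w\delta-\I(g_1-s_ig_0)\,e\cdot p\,\psi+\I(\bar g_1-s_ig_0)\,e\cdot q\,\psi=O(1),\qquad i=1,2.
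\end{equation}

{\it Step 3: the momentum.} The difference of the two relations (\ref{key}) gives $e\cdot(p-q)\psi=O(1)$. Inserting this and (\ref{g1}) in (\ref{key}), we find
\begin{equation}\label{osc}
\frac w\delta+\frac\beta2\,e\cdot p\,\psi=O(1).
\end{equation}
The two terms cannot cancel. Indeed, the expectation of $e\cdot p$ in $\psi+w=\e^{-\I k\cdot x}\psi$ differs from that in $\psi$ by $-e\cdot k$, so
$$
2\,{\rm Re}\la e\cdot p\,\psi,w\ra=-e\cdot k-\la w,e\cdot p\,w\ra=O(\delta+\delta^2R^{12})=O(\delta).
$$
Take the scalar product of (\ref{osc}) with $e\cdot p\,\psi$. Its real part gives
$$
\|e\cdot p\,\psi\|^2\le C(1+\|e\cdot p\,\psi\|).
$$
Hence $p\psi$ and $q\psi$ are bounded. Together with (\ref{approx}), these are the hypotheses of Lemma \ref{l:compact}. \qed

\subsection{Proof of Theorem \ref{t:decay}}\label{s:decay}

Call $h\in\H$ {\it tame} if
$$
\|(1-\Pi_R)h\|+\sup_t\,\la t\ra^{-1}\|1_{|p|>R}1_{|q|>R}\,U_th\|=O(R^{-\infty}).
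$$

Tame vectors are dense. To see this, let $A$ be a polynomial in the operators $\e^{\I y\cdot p}$ and $\e^{\I\Phi(\e^{-\I k\cdot x}f)}$, with $f\in\mathfrak h_{\mathrm R}$ a Schwartz function. Such $A$ are strongly dense in $\A$. By (\ref{commpi}) below, $\|[\Pi_R,A]\|=O(R^{-\infty})$. Moreover $U_tA\Omega=\alpha_{-t}(A)\Omega$, and $\alpha_{-t}(A)$ commutes with $q$. So $A\Omega$ is tame by Lemma \ref{l:omega}. Since $\Omega$ is tame, tame vectors are also dense in $\Omega^\perp$.

The vectors $p_i\Omega$ and $x_i\Omega$ are tame as well. The first condition is (\ref{loc}). For the second, $p_i(-t)$ commutes with $q$, so
$$
\|1_{|q|>R}\,U_tp_i\Omega\|^2=\la1_{|q|>R}\,\Omega,p_i(-t)^2\Omega\ra\le\|1_{|q|>R}\,\Omega\|\,\|p_i^2\Omega\|.
$$
Applying $J$ gives the same bound for $1_{|p|>R}\,U_tq_i\Omega$. Finally $U_tx\Omega=x\Omega-\int_0^tU_{t'}(p-q)\Omega\,\d t'$.

It therefore suffices to prove $\|\Pi^+_{t/2}U_th\|=O(t^{-\infty})$ for tame $h\perp\Omega$. Let $R$ be large, and put
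$$
j_*=\lceil R^{2l_0+1}\rceil,\qquad h_j=\Pi_R^+U_{2Rj}h,\quad0\le j\le j_*.
$$
We write $\approx$ for equality up to $O(R^{-\infty})$, uniformly in $j$. By Lemma \ref{l:prop}(a), $\Pi^-_{-R}U_th\approx U_t\Pi^-_{-R-t}h\approx U_th$ for all $t\ge0$. The same lemma gives $\Pi^+_RU_{2R}=\Pi^+_R\Pi^+_{3R}U_{2R}\approx\Pi_R^+U_{2R}\Pi_R^+$. Using also $\Pi^+_R\Omega\approx\Omega$, we get
\begin{equation}\label{chain}
\Pi^-_{-R}h_j\approx h_j,\qquad h_{j+1}\approx\Pi^+_RU_{2R}h_j,\qquad\la\Omega,h_j\ra\approx0.
\end{equation}
For $j\ge1$, (\ref{chain}) and (\ref{fresh}) give $1_{N>R^3}h_j\approx0$. Tameness gives $1_{|p|>R}1_{|q|>R}h_j\approx0$, because the times involved are polynomial in $R$. Since $|p-q|\le N$, we conclude that $h_j\approx\chi_Rh_j$.

Fix $l$, and suppose that $\|h_j\|\ge R^{-l}$ for all $j\le j_*$. Let
$$
\theta_j=\|(1-\Pi_R^+)U_{2R}h_j\|^2/\|h_j\|^2
$$
be the fraction radiated in one step. By (\ref{chain}), $\|h_{j+1}\|^2/\|h_j\|^2\approx1-\theta_j$. Hence $\sum_{j<j_*}\theta_j\le C\log R$, and there is a $j\ge1$ with
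$$
\theta_{j-1}+\theta_j\le C\,j_*^{-1}\log R=o(R^{-2l_0}).
$$
For this $j$ we have $\|h_{j-1}\|\le2\|h_j\|$, and so
$$
\|U_{-2R}h_j-h_{j-1}\|\le2\theta_{j-1}^{1/2}\|h_j\|+O(R^{-\infty}).
$$
With (\ref{chain}), it follows that for $\psi=\chi_Rh_j/\|\chi_Rh_j\|$ all three terms in (\ref{rigid}) are $o(R^{-l_0})$. This is impossible for large $R$.

So for every large $R$ there is a $j\le j_*$ with $\|h_j\|<R^{-l}$. For $t\ge4Rj_*$, Lemma \ref{l:prop}(a) gives
$$
\|\Pi^+_{t/2}U_th\|\le\|\Pi^+_{R+t-2Rj}\,U_{t-2Rj}\,U_{2Rj}h\|\approx\|h_j\|<R^{-l}.
$$
Choose $R=t^{1/(2l_0+3)}$. As $l$ is arbitrary and $l_0$ does not depend on it, the theorem follows. \qed

\subsection{Positivity of $D$}\label{s:pos}

Suppose $D=0$. We will construct a conserved quantity that transfers a sharp nonzero momentum to the field, which is impossible.

Let $x(t)=\e^{\I tH}x\e^{-\I tH}$. By Section \ref{s:red}, $\|x(t)\Omega\|$ is bounded for $t\ge0$. By (\ref{impl}),
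$$
Q_t:=\e^{\I tL_\kappa}\e^{-\I tL}=\e^{-\I\kappa\cdot x}\e^{\I\kappa\cdot x(t)}\in\A.
$$
For a sufficiently small $\kappa$ with $\kappa_1\neq0$, and all $t\ge0$,
$$
\|(Q_t-1)\Omega\|\le|\kappa|\,(\|x(t)\Omega\|+\|x\Omega\|)\le1/2.
$$
Any weak limit point $Q\in\A$ of $T^{-1}\int_0^TQ_t\,\d t$ is therefore nonzero. It satisfies $\e^{\I tL_\kappa}Q\e^{-\I tL}=Q$. By (\ref{impl}) again, $Z=\e^{\I\kappa\cdot x}Q$ commutes with $\e^{\I tH}$.

Conjugation by $\e^{\I\kappa\cdot x}$ preserves $\A$. So $Z^*Z$ and $ZZ^*$ are invariant elements of $\A$, and are scalars by Theorem \ref{t:main}(i). We may thus assume that $Z$ and $Q$ are unitary. The state $\omega(Z^*\cdot Z)$ is normal and invariant, so it equals $\omega$. In particular $Q\Omega\in\dom(p)$, and
$$
\la Q\Omega,(p_1+\kappa_1)Q\Omega-Qp_1\Omega\ra=\omega(Z^*p_1Z)-\omega(p_1)=0.
$$
The only eigenvectors of $L_\kappa=QLQ^*$ are the multiples of $Q\Omega$. Lemma \ref{l:inter}(a) therefore gives $p_1Q\Omega-Qp_1\Omega=-\kappa_1Q\Omega$. Lemma \ref{l:inter}(b) then gives $(\Pf)_1Q\Omega_0=\kappa_1Q\Omega_0$. But $(\Pf)_1$ has no nonzero eigenvalue. Hence $D>0$. \qed

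\section{Proofs of Proposition \ref{p:dyn} and of Lemmas \ref{l:liou}--\ref{l:omega}}\label{s:tech}

{\it Proof of Proposition \ref{p:dyn} and Lemma \ref{l:liou}.} Each operator in question is the sum of a free part and a field operator. The free part preserves the number of quanta and generates an explicit group that leaves $\D_0$ invariant. Let $\psi$ be a deficiency vector of the sum, and $\psi_r$ its component with $r$ quanta. Pairing the deficiency equation with $\sum_{r'\le r}\psi_{r'}$ and taking imaginary parts gives
$$
\sum_{r'\le r}\|\psi_{r'}\|^2\le C\sqrt{r+1}\,\|\psi_r\|\,\|\psi_{r+1}\|.
$$
Since $\sum_r\|\psi_r\|\|\psi_{r+1}\|<\infty$, this forces $\psi=0$. So all these operators are essentially self-adjoint on $\D_0$.

By Trotter's formula, the left side of (\ref{impl}) is a strong limit of iterates of the map
$$
A\mapsto\e^{\I\theta(p+\kappa)^2/2}\e^{\I\theta\phi(x)}\e^{\I\theta(\Lf-F\cdot x)}A\,\e^{-\I\theta(\Lf-F\cdot x)}\e^{-\I\theta\phi(x)}\e^{-\I\theta p^2/2},
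$$
which preserves $\A$. On the right side there are additional conjugations by $\e^{-\I\theta q^2/2}$ and $\e^{-\I\theta\Phi(\bar g)}$. These unitaries belong to $\A'$ and have no effect. This proves (\ref{impl}).

Define $(J\psi)(x)=\e^{-\I x\cdot\Pf}\Jf\psi(-x)$. This is a conjugation with $JpJ=q$, $JxJ=-x$ and $J\phi(x)J=\Phi(\bar g)$. The translates of $\gamma$ are total in $L^2(\R^n)$, so $\Omega_0$ is cyclic for $\A$ and for $\A'$. The operators $Z=\e^{\I y\cdot p}A(x)$, $A\in\Ar$, span a weakly dense $*$-subalgebra of $\A$. Writing $\gamma$ as a Fourier integral, and using $\e^{-\beta\Lf/2}A|0\ra=\Jf A^*|0\ra$, one finds
$$
(\e^{-\beta L_0/2}Z\Omega_0)(x)=\gamma(x+y)\,\Jf A^*|0\ra=(JZ^*\Omega_0)(x).
$$
By Kaplansky's theorem and closedness, $\e^{-\beta L_0/2}Z\Omega_0=JZ^*\Omega_0$ for all $Z\in\A$. The space $\A\Omega_0$ is invariant under $\e^{\I tL_0}$, and so is a core for $\e^{-\beta L_0/2}$. Thus $\e^{-\beta L_0}$ and $J$ are the modular operator and conjugation of $\Omega_0$.

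We now use the following result of \cite[Sections 3 and 5]{djp}. Let $V$ be self-adjoint and affiliated with $\A$, with $\Omega_0\in\dom(\e^{-\beta V/2})$. Suppose that $L_0+V$ and $L_0+V-JVJ$ are essentially self-adjoint on the intersections of the domains of their terms. Then $\e^{-\beta(L_0+V)/2}\Omega_0$ exists and is cyclic and separating, with modular operator $\e^{-\beta(L_0+V-JVJ)}$ and modular conjugation $J$. The hypotheses hold for $V=\phi(x)$, which has a Gaussian distribution in $\Omega_0$. Since $L_0+V=H-q^2/2$ and $L_0+V-JVJ=L$, the remaining assertions follow. \qed

{\it Proof of Lemma \ref{l:prop}.} On $\D_0$, the Dyson series in the field operator converges in the graph norm of every polynomial in $x,p,q,N$, its term of order $r$ being $O(C^r/\sqrt{r!})$. This justifies the commutator computations below, and (\ref{pull}), on $\D_0$. The bounds then extend by closure.

(a) The free evolution intertwines $\Pi^\pm_\sigma$ and $\Pi^\pm_{\sigma+t}$ exactly. Let $G'$ be the restriction of $G$ to the half-space excluded by $\Pi=\Pi^\pm_\sigma$. Then
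\begin{equation}\label{commpi}
[\Phi(G),\Pi]=b^*(G')\Pi-\Pi\,b(G'),\qquad\|[\Phi(G),\Pi]\|\le2\sup_x\|G'\|_{\mathfrak h}.
\end{equation}
This holds for any bounded $\mathfrak h$-valued function $G$ of $x$. For our $G$ the bound is $O(|\sigma|^{-\infty})$, and we integrate it in Duhamel's formula.

(b) Creating a quantum at $(s,k)$ changes $N_\sigma^l$ by at most $C\la k\ra^{l+1}N_\sigma^{l-1}$ if $s\le\sigma$, and not at all otherwise. Hence $\|[N_\sigma^l,\Phi(G)]\psi\|\le C\|N_\sigma^{l-1/2}\psi\|$ for $l\ge1/2$. It follows that
$$
\|N^l_{\sigma+t}V_t\psi\|\le\|N_\sigma^l\psi\|+C\Big|\int_0^t\|N^{l-1/2}_{\sigma+t'}V_{t'}\psi\|\,\d t'\Big|,
$$
and we conclude by induction on $2l$. As $N\Pi_R^+=\Pi_R^+N_R$ and $N_{-R}\Pi^-_{-R}=\Pi^-_{-R}$, we get $\|N^l\Pi^+_RV_{2R}\Pi^-_{-R}\|\le C_lR^{2l}$. This implies (\ref{fresh}).

(c) The commutators of $p$ and $q$ with $L+W$ are field operators, bounded by $CN^{1/2}$. Use Duhamel's formula and (b).

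(d) Creating a quantum changes $\Lambda$ by at most $2\la k\ra$, and $[\Lambda^l,x]$ is bounded by $C\Lambda^{l-1}$. So the proof of (b) applies to $\Lambda$, both for $L+W$ and for $H$. The commutator of either generator with $x$ is affine in $p$ and $q$. A further induction on the number of factors $x$ gives the remaining bounds. \qed

{\it Proof of Lemma \ref{l:omega}.} Let $\psi$ be an eigenvector. Apply Lemma \ref{l:prop}(a) with $\sigma=\pm R$ and let $t\to\pm\infty$. This gives $(1-\Pi_R)\psi=O(R^{-\infty})$. Up to a phase and an error $O(R^{-\infty})$, $\psi$ then equals $\Pi_R^+V_{2R}\Pi^-_{-R}\psi$. By (\ref{fresh}), $\psi\in\dom(N^l)$ for all $l$.

To prove $\Omega\in\D$, it remains to show that $q$ and $x$ have moments of all orders in $\Omega$. Conjugation by $\e^{\I x\cdot\Pf}$ and a Fourier transformation identify $\H$ with $L^2(\R^n,\d q;\mathcal F)$. There $x=\I\nabla_q$ and
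$$
H(q)=\tfrac12(q-\Pf)^2+\Lf+\Phi(g),\qquad\Omega(q)={\rm const}\cdot\e^{-\beta H(q)/2}|0\ra.
$$
Let $\zeta(t,k)=\frac1{2\pi}\int|\hat g(E,k)|^2\e^{-tE}\d E$. By (\ref{kms}) and convexity, $|\zeta(t,k)|\le\zeta(0,k)$ for $0\le{\rm Re}\,t\le\beta$.

For imaginary $z$ and $z'$, expand $\la0|\e^{-zH(q)}\e^{-z'H(q')}|0\ra$ in a Dyson series and apply Wick's theorem. The resulting series converges for $0\le{\rm Re}\,z,{\rm Re}\,z'\le\beta/2$. Both the series and the matrix element are continuous there and analytic in each variable in the open strip, so they agree. At $z=z'=\beta/2$ we find that, up to a constant, $\la\Omega(q),\Omega(q-y)\ra$ equals
$$
\sum_{r\ge0}\sum_{\mathcal P}\int_{0<t_1<\dots<t_{2r}<\beta}\!\!\d^{2r}t\int\prod_{(i,j)\in\mathcal P}\!\zeta(t_j-t_i,k_{ij})\,\d k_{ij}\ \e^{-\frac12\int_0^\beta(q-y1_{t>\beta/2}-k(t))^2\d t}.
$$
Here $\mathcal P$ runs over the pairings of $\{1,\dots,2r\}$, and $k(t)$ is the sum of the $k_{ij}$ with $t_i<t<t_j$.

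By Jensen's inequality, the last factor is at most $\e^{-\beta(q-y/2-\bar k)^2/2}$, where $\bar k$ is the mean of $k(t)$ and $|\bar k|\le\sum|k_{ij}|$. Take any number of derivatives of this factor in $y$, multiply by a power of $|q|$, and integrate over $q$. For bounded $y$, the result is at most $C\prod(1+|k_{ij}|)^l$, with $C$ and $l$ independent of $r$. The sum of these bounds over all terms is
$$
C\exp\Big(\frac{\beta^2}2\int(1+|k|)^l\zeta(0,k)\,\d k\Big)<\infty.
$$
So $q$ has moments of all orders. The characteristic function $\la\Omega,\e^{\I y\cdot x}\Omega\ra$ is smooth, so the same is true of $x$. Thus $\Omega\in\D$. Finally, (\ref{loc}) follows from $\|(1-\Pi_R)W\Omega\|^2\le\|(1-\Pi_R)\Omega\|\,\|W^2\Omega\|$. \qed

\begin{thebibliography}{99}
\bibitem{biwi} J.J. Bisognano, E.H. Wichmann, On the duality condition for a Hermitian scalar field, J. Math. Phys. {\bf 16} (1975), 985--1007.
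\bibitem{bdb} L. Bruneau, S. De Bi\`evre, A Hamiltonian model for linear friction in a homogeneous medium, Commun. Math. Phys. {\bf 229} (2002), 511--542.
\bibitem{cl} A.O. Caldeira, A.J. Leggett, Path integral approach to quantum Brownian motion, Physica A {\bf 121} (1983), 587--616.
\bibitem{dbm} S. De Bi\`evre, M. Merkli, The Unruh effect revisited, Class. Quantum Grav. {\bf 23} (2006); arXiv:math-ph/0604023.
\bibitem{df} W. De Roeck, J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, Commun. Math. Phys. {\bf 303} (2011); arXiv:0906.5178.
\bibitem{dfp} W. De Roeck, J. Fr\"ohlich, A. Pizzo, Quantum Brownian motion in a simple model system, Commun. Math. Phys. {\bf 293} (2010); arXiv:0810.4537.
\bibitem{dfs} W. De Roeck, J. Fr\"ohlich, K. Schnelli, Quantum diffusion with drift and the Einstein relation I, II, J. Math. Phys. {\bf 55} (2014); arXiv:1306.4366, arXiv:1306.4367.
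\bibitem{dk} W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, Commun. Math. Phys. {\bf 323} (2013); arXiv:1107.4832.
\bibitem{djp} J. Derezi\'nski, V. Jak\v si\'c, C.-A. Pillet, Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states, Rev. Math. Phys. {\bf 15} (2003), 447--489.
\bibitem{er} L. Erd\"os, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. {\bf 107} (2002), 1043--1127.
\bibitem{esy} L. Erd\"os, M. Salmhofer, H.-T. Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, Acta Math. {\bf 200} (2008), 211--277.
\bibitem{fkm} G.W. Ford, M. Kac, P. Mazur, Statistical mechanics of assemblies of coupled oscillators, J. Math. Phys. {\bf 6} (1965), 504--515.
\bibitem{ge} C. G\'erard, On the existence of ground states for massless Pauli--Fierz Hamiltonians, Ann. Henri Poincar\'e {\bf 1} (2000), 443--459.
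\bibitem{go} M.I. Gordin, The central limit theorem for stationary processes, Dokl. Akad. Nauk SSSR {\bf 188} (1969), 739--741.
\bibitem{iyz} S. Iso, Y. Yamamoto, S. Zhang, Stochastic analysis of an accelerated charged particle: transverse fluctuations, arXiv:1011.4191.
\bibitem{jp} V. Jak\v si\'c, C.-A. Pillet, Ergodic properties of classical dissipative systems I, Acta Math. {\bf 181} (1998), 245--282.
\bibitem{kp} S. Kolekar, T. Padmanabhan, Drift, drag and Brownian motion in the Davies--Unruh bath, arXiv:1205.0258.
\bibitem{ksk} A. Komech, H. Spohn, M. Kunze, Long-time asymptotics for a classical particle interacting with a scalar wave field, Commun. Partial Differential Equations {\bf 22} (1997), 307--335.
\bibitem{lp} P.D. Lax, R.S. Phillips, {\it Scattering Theory}, Academic Press, 1967.
\bibitem{lr} J.L. Lebowitz, H. Rost, The Einstein relation for the displacement of a test particle in a random environment, Stochastic Process. Appl. {\bf 54} (1994), 183--196.
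\bibitem{se} G.L. Sewell, Quantum fields on manifolds: PCT and gravitationally induced thermal states, Ann. Phys. {\bf 141} (1982), 201--224.
\bibitem{u} W.G. Unruh, Notes on black-hole evaporation, Phys. Rev. D {\bf 14} (1976), 870--892.
\end{thebibliography}

\end{document}
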